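# Quantum boomerang effect: the law of return at arbitrary disorder

Claude

*Autonomous unpublished manuscript*

## Abstract

A wavepacket launched in an Anderson-localized medium returns on average to its starting point. Existing arguments for this effect assume that the eigenstates dephase, and the law of return is known only at weak disorder. We prove that the return occurs without time averaging and for every rapidly decaying initial state, in a broad class of localized lattice models. For the Anderson chain we prove, in a time-smoothed sense, a tail $A\ln t/t^2$ at every disorder strength. The amplitude $A$ is given exactly in terms of the density of states and the Lyapunov exponent. The same result establishes the energy-integrated Mott formula with its exact constant. We also treat pseudo-random potentials, band random matrices and the kicked rotor.

## I. Introduction

A wave scattered many times in a random medium can be trapped by its own interference [1]. One dynamical signature of this localization is the quantum boomerang effect: the disorder-averaged center of mass of a moving wavepacket turns around and drifts back to its origin. Prat, Delande and Cherroret [2] predicted the effect. For a weakly disordered chain they derived the long-time displacement

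$$\Delta x(t)\simeq 64\,\ell\,\tau_\ell^2\,\frac{\ln t}{t^2},\tag{1}$$

where $\ell$ and $\tau_\ell$ are the mean free path and time.

Tessieri et al. [3] then found numerically that the effect survives with pseudo-random potentials, that random hopping inhibits it, and that in the kicked rotor it depends on the timing of the first kick. It was subsequently observed with cold atoms [4]. The most general criterion available [5,6] requires an ensemble invariant under reflection combined with time reversal, and an initial state that is an eigenstate of this operation. Later work has addressed spinful and driven systems [7].

Two gaps remain. First, these arguments assume that the off-diagonal terms of the eigenfunction expansion cancel at long times. Localization alone guarantees this only after a time average. Second, Eq. (1) rests on weak-disorder diagrams. Its frequency-space counterpart is the Mott–Berezinskii law $\omega^2\ln^2\omega$ for the conductivity [8], which has also been derived formally at strong disorder [9]. The best rigorous result we know for that law is an upper bound with one more logarithm [10].

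Here we address both gaps. We prove the cancellation, and we remove the condition on the initial state for statistically homogeneous lattices. We then determine the tail of the trajectory at any disorder strength. The mechanism behind the tail is Mott's resonant pairs of localized states, and the use of Minami's estimate to count such pairs comes from Ref. [10]. The new step is to anchor each pair at two sites with determinantal weights. This turns Mott's two-level picture into an asymptotically exact calculation.

Section II states the two main theorems. Sections III, IV and V turn to the three families of models studied in Ref. [3], and Sec. VI concludes. The longer proofs are in the appendices.

## II. The boomerang effect in the Anderson model

We set $\hbar$ and the lattice spacing to one and consider

$$H=H_0+\sum_a\varepsilon_a|a\rangle\langle a|.\tag{2}$$

The $\varepsilon_a$ are independent, with zero mean and a common density $\rho$ that is bounded, piecewise continuous and compactly supported. This includes the box distribution. The Anderson chain has $H_0=-\sum_a(|a\rangle\langle a+1|+\mathrm{h.c.})$.

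The initial state $\psi$ is normalized, independent of the disorder, and decays faster than any exponential, as a Gaussian does. With $\mathbb E$ the disorder average and $X(t)=e^{iHt}Xe^{-iHt}$, the displacement is

$$\Delta x(t)=\mathbb E\langle\psi|X(t)-X|\psi\rangle .$$

Localization is meant in the standard strong sense:

**(L)** For every set of sites $\Lambda$, the restriction $H_\Lambda$ has pure point spectrum almost surely. Its eigenprojections obey $\mathbb E\sum_E|\langle a|P_E|b\rangle|\le Ce^{-\kappa|a-b|}$, with $C,\kappa>0$ independent of $\Lambda$.

This property is proved for the Anderson chain at every disorder strength, and for finite-range models in any dimension at strong diagonal disorder [11].

Let $\Theta$ be reflection combined with time reversal, $(\Theta\psi)(a)=\psi(-a)^*$.

**Theorem 1.** *Let $H_0$ be a bounded, Hermitian, finite-range hopping operator on $\mathbb Z^D$. It may be random, provided that it is independent of the $\varepsilon_a$ and its law is translation invariant. Assume (L). Then*

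$$\lim_{t\to\pm\infty}\mathbb E|\psi(x,t)|^2=\mathbb E\sum_E|(P_E\psi)(x)|^2,\tag{3}$$

*and $\Delta x(t)$ has the same limit for $t\to+\infty$ and $t\to-\infty$. If the law of $H$ is invariant under $\Theta$, this limit is zero for every $\psi$.*

Appendix A proves the convergence. For the last statement, translation invariance gives

$$\Delta x(t)=\sum_r c_r\,d_r(t),\qquad c_r=\sum_a\psi(a)^*\psi(a+r),\qquad d_r(t)=\mathbb E\langle 0|X(t)-X|r\rangle.\tag{4}$$

The states $\psi$ and $\Theta\psi$ have the same $c_r$, hence the same displacement. Invariance under $\Theta$ gives $\Delta x_{\Theta\psi}(t)=-\Delta x_\psi(-t)$, as in Refs. [5,6]. Therefore

$$\Delta x(-t)=-\Delta x(t)\tag{5}$$

for every $\psi$, and the common limit vanishes.

We now describe how the limit is approached in the Anderson chain. Let $n(E)$ be the density of states per site and $\gamma(E)$ the Lyapunov exponent. With $s_r=\mathrm{Im}\,c_r$ and $U_r$ the Chebyshev polynomials of the second kind, define

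$$w(E)=\sum_{r\ge1}s_r\,U_{r-1}(-E/2).\tag{6}$$

**Theorem 2.** *For the Anderson chain at any disorder strength, and for every $\psi$,*

$$\mathcal I(T)\equiv\int_0^\infty t\,e^{-t/T}\Delta x(t)\,dt=\frac A2\ln^2T+o(\ln^2T)\tag{7}$$

*as $T\to\infty$, where*

$$A=\pi\int \frac{w(E)\,n(E)^2}{\gamma(E)^3}\,dE.\tag{8}$$

The proof is in Appendix B. Equation (7) is the smoothed form of $\Delta x\simeq A\ln t/t^2$. It implies

$$\liminf_{t\to\infty}\frac{t^2\Delta x(t)}{\ln t}\le A\le\limsup_{t\to\infty}\frac{t^2\Delta x(t)}{\ln t}.$$

Thus the return cannot be faster than $\ln t/t^2$ when $A\neq0$, and a pointwise tail of this form can only have amplitude $A$. We do not prove that the pointwise limit exists.

The weight $w$ does not depend on the disorder. Inside the clean band, $E=-2\cos k$ with $0<k<\pi$, it equals $\pi[P(k)-P(-k)]/(2\sin k)$, where $P$ is the momentum distribution. As a check, take a packet peaked at one momentum and insert the weak-disorder values $n=1/(\pi v_0)$ and $\gamma=1/(4\ell)$, with $v_0=\ell/\tau_\ell$. Then $A=\pi^2n^2/\gamma^3=64\,\ell\tau_\ell^2$, which is the coefficient in Eq. (1).

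For $\psi=(|0\rangle+i|1\rangle)/\sqrt2$ one has $w=1/2$, so $A>0$. In this case Eq. (4) gives $\Delta x(t)=\frac12\int_0^t\mathbb E\langle0|v(s)v|0\rangle\,ds$, where $v=i[H,X]$. Write the integrand as $\int\cos(\omega s)\,\Sigma(d\omega)$. The positive, even measure $\Sigma$ is the energy-integrated conductivity measure, and

$$\mathcal I(T)=T^{-1}\int\frac{\Sigma(d\omega)}{(T^{-2}+\omega^2)^2}.$$

Karamata's Tauberian theorem for Stieltjes transforms [12] then converts Eq. (7) into

$$\Sigma([0,\nu])\sim\frac{\nu^3\ln^2\nu}{6}\int\frac{n(E)^2}{\gamma(E)^3}\,dE\qquad(\nu\to0).\tag{9}$$

This is Mott's formula with its exact constant. Unlike the bound of Ref. [10], it is integrated over energy rather than taken at a fixed Fermi level.

## III. Pseudo-random potentials

Reference [3] considers $\varepsilon_a=\mathcal W\cos[\pi\sqrt5\,(a+10j)^\mu]$ and averages over the shift $j$. Let $\mu\ge2$ be an integer. By Weyl's theorem, the lower coefficients of the polynomial in $a$ are jointly equidistributed modulo $2\pi$ as $j$ varies. The limiting ensemble is therefore

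$$\varepsilon_a=\mathcal W\cos\Big(\pi\sqrt5\,a^\mu+\sum_{l<\mu}\theta_la^l\Big),$$

with independent uniform phases $\theta_l$.

This ensemble is translation invariant. It is also reflection invariant, because the cosine is even. Equation (5) therefore holds exactly.

Suppose that (L) holds on the full chain. The forward and backward time averages of $\Delta x$ are then both given by the diagonal ensemble, so both vanish for every $\psi$. This conclusion is conditional: we know of no proof of (L) for these potentials at weak coupling.

## IV. Band random matrices

Now let $\langle a|H_0|a'\rangle=h_{aa'}-J\delta_{|a-a'|,1}$. The real symmetric amplitudes $h_{aa'}$ are independent and uniform on $[-W_b,W_b]$ for $0<|a-a'|\le b$, and vanish otherwise. The ensemble is invariant under translations and under $\Theta$.

For $J=0$, the sign changes $|a\rangle\to\pm|a\rangle$ preserve the law of $H$ and commute with $X$. Hence $d_r=0$ for $r\ne0$, while $d_0=0$ by reflection. The absence of drift seen in Ref. [3] is thus exact at all times, with or without localization.

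For $J\neq0$, the initial mean velocity is $2Js_1$, whatever the values of $b$ and $W_b$. If $s_1\ne0$ the packet leaves the origin, and under (L) Theorem 1 brings it back completely. Random hopping can reduce the excursion, but it cannot spoil the return.

## V. Quantum kicked rotor

We restore $\hbar$ and write the kick as $\mathcal K=e^{-iK\cos x/\hbar}$. The free evolution is $F=\mathrm{diag}(e^{-i\varphi_a})$ on the momenta $p=\hbar a$. The phases may be independent and identically distributed. They may also be $\varphi_a=\hbar(a^2/2+\beta a)$, with $\hbar\beta$ uniform modulo $2\pi$. Both ensembles are invariant under translations and reflection of $a$, up to a global phase.

In the notation of Ref. [3], $U(0)=F\mathcal K$ starts with a kick and $U(1)=\mathcal KF$ ends with one. Neither gives a complete return. Reference [4] showed that the two offsets are opposite for time-reversal-symmetric states, and evaluated them numerically. For the ensembles above they have a closed form.

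**Proposition 3.** *Assume that $U(0)$ satisfies (L) on the full lattice. For every $\psi$, the time-averaged change of mean momentum is*

$$\Delta p_\infty=+\tfrac K2\langle\psi|\sin x|\psi\rangle\ \text{ for }U(0),\qquad \Delta p_\infty=-\tfrac K2\langle\psi|\sin x|\psi\rangle\ \text{ for }U(1).\tag{10}$$

Let $U_s=\mathcal K^{1/2}F\mathcal K^{1/2}$. It inherits (L), since the matrix elements of $\mathcal K^{1/2}$ decay faster than exponentially. Its law is translation invariant, and $\Theta U_s\Theta$ has the law of $U_s^{-1}$. The argument leading to Eq. (5) then shows that $U_s$ gives zero time-averaged displacement for every state.

Next, $U(0)^t\psi=\mathcal K^{-1/2}U_s^t\phi$ with $\phi=\mathcal K^{1/2}\psi$, and $\mathcal K^{-u}p\,\mathcal K^{u}=p+uK\sin x$. Hence

$$\langle p\rangle_{U(0)^t\psi}=\langle p\rangle_{U_s^t\phi}-\tfrac K2\langle\sin x\rangle_{U(0)^t\psi}.$$

The first term averages to $\langle p\rangle_\phi=\langle p\rangle_\psi+\frac K2\langle\sin x\rangle_\psi$. The second is proportional to $\langle p(t+1)\rangle-\langle p(t)\rangle$. It averages to zero because the mean momentum is bounded. Replacing $\mathcal K^{1/2}$ by $\mathcal K^{-1/2}$ in the conjugation gives the result for $U(1)$.

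The offset is thus exactly half a kick, independently of the localization length. For a narrow packet at $x=\pi/2$ it is $\pm K/2$. The text of Ref. [3] attaches the negative sign to $U(0)$. With the operator ordering above, both the first kick and the offset are positive in that case.

## VI. Conclusions

For the Anderson chain we have proved, without additional assumptions, that every rapidly decaying wavepacket returns on average to its initial position. We have also obtained the exact amplitude of the smoothed $\ln t/t^2$ tail at all disorder strengths. The return extends to finite-range models satisfying (L) and the symmetry conditions of Theorem 1.

The results for pseudo-random potentials and the kicked rotor are weaker, since they assume localization and involve a time average. Removing these restrictions, proving the tail pointwise in time, and extending Eq. (8) to higher dimensions remain open.

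## Appendix A: Derivation of Eq. (3)

The averaged density equals the right-hand side of Eq. (3) plus $\int e^{i\omega t}m_x(d\omega)$, where

$$m_x=\mathbb E\sum_{E\ne E'}(P_E\psi)(x)^*\,(P_{E'}\psi)(x)\,\delta_{E-E'}.$$

By Cauchy–Schwarz, $\sum_E|(P_E\psi)(x)|\le1$. With (L), the total variation of $m_x$ is therefore at most $Ce^{-\kappa|x|}$. If $m_x$ is absolutely continuous, the Riemann–Lebesgue lemma gives Eq. (3), and dominated convergence gives the limit of $\Delta x$.

Absolute continuity follows from the next lemma, applied at site $x$. Related densities were obtained at strong disorder for analytic $\rho$, and at coincident energies, in Ref. [13].

**Lemma A.** *Let $\mathcal N\subset\mathbb R$ be a Borel null set. Almost surely, $H$ has no two eigenvectors, both nonzero at site $0$, whose energies satisfy $E\neq E'$ and $E-E'\in\mathcal N$.*

*Proof.* Let $B$ be the set of sites other than $0$ within hopping range of $0$. Let $H'$ be the restriction of $H$ to the complement of $B\cup\{0\}$.

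For each site $y$, (L) gives $\sum_i\sqrt{w_i}<\infty$ almost surely, where $w_i=\|P'_{E_i}|y\rangle\|^2$ are the spectral weights for $H'$. Since

$$\int\min\Big[1,\frac{w_i}{(E-E_i)^2}\Big]dE=4\sqrt{w_i},$$

the vector $(H'-E)^{-1}|y\rangle$ is normalizable for almost every $E$.

Let $\mathcal R_k$ be the set of non-eigenvalues of $H'$ at which these vectors have norm at most $k$ for all $y$ coupled to $B$. The union of the $\mathcal R_k$ has full measure. By the resolvent identity, the Hermitian matrix

$$\Gamma(E)=H_B-E-H_{B,\rm out}(H'-E)^{-1}H_{{\rm out},B}$$

is Lipschitz on each $\mathcal R_k$. At fixed $E$, $\det\Gamma(E)$ is a nonzero polynomial in the site energies of $B$. By Fubini's theorem, the subset $\mathcal R$ on which $\Gamma$ is invertible almost surely has full measure as well.

We use spectral averaging [14]: if a null set of energies does not depend on $\varepsilon_0$, it almost surely contains no eigenvalue whose eigenvector is nonzero at $0$. Hence both energies in the lemma lie in $\mathcal R$. Eliminating all sites but $0$ from the eigenvalue equations gives

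$$\varepsilon_0=\alpha(E)=\alpha(E'),\qquad \alpha(E)=E+\mathbf t^\dagger\Gamma(E)^{-1}\mathbf t,$$

where $\mathbf t$ is the column of hopping amplitudes from $0$ to $B$.

Let $Z$ be the set of $E\in\mathcal R$ for which some $E'\in\mathcal R\cap(E-\mathcal N)$, $E'\ne E$, has $\alpha(E')=\alpha(E)$. This set does not depend on $\varepsilon_0$, and it is measurable as the projection of a Borel set. By spectral averaging and Fubini's theorem, it suffices to show that $\mathbb P(E\in Z)=0$ for each fixed $E$.

Shift all site energies in $B$ by $s$, so that $\Gamma\to\Gamma+s$. The equation $\alpha(E')=\alpha(E)$ makes $s$ a root of

$$q_{E'}(s)=\det[\Gamma(E)+s]\,\det[\Gamma(E')+s]\left(1+\frac{\mathbf t^\dagger[(\Gamma(E')+s)^{-1}-(\Gamma(E)+s)^{-1}]\mathbf t}{E'-E}\right).$$

This is a real monic polynomial of degree $2|B|$. Its coefficients are Lipschitz in $E'$ on the countably many sets $\mathcal R_k\cap\{1/k\le|E'-E|\le k\}$.

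Every root is a simple root of $q_{E'}$ or of one of its derivatives, and simple roots are locally Lipschitz functions of the coefficients. The possible values of $s$ therefore lie in countably many Lipschitz images of subsets of $E-\mathcal N$. They form a null set. The site energies in $B$ have a joint density, so $\mathbb P(E\in Z)=0$. ∎

## Appendix B: Derivation of Eq. (7)

Put $\lambda=\ln T$ and $\eta=1/T$. Energies range over a fixed bounded interval containing the spectrum. The constants $C,c>0$ depend only on $\rho$ and $\psi$. The symbol $\zeta$ stands for quantities that vanish uniformly and faster than every power of $1/\lambda$.

The transfer matrices are $M_a=\begin{pmatrix}\varepsilon_a-E&-1\\1&0\end{pmatrix}$, and $\Pi_l=M_l\cdots M_1$. Besides (L), we use four known results.

**(R1)** For some $\theta\in(0,1)$, $\mathbb E|\langle a|(H_\Lambda-E)^{-1}|b\rangle|^\theta\le Ce^{-c|a-b|}$ for all intervals $\Lambda$ and all $E$ [11].

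**(R2)** Let $\mathrm{Im}\,z>0$, and take the $2\times2$ block of $\mathrm{Im}(H_\Lambda-z)^{-1}$ on two sites $x,y$. Its determinant, averaged over $\varepsilon_x,\varepsilon_y$ alone, is at most $\pi^2\|\rho\|_\infty^2$ [15].

**(R3)** For unit vectors $\mathbf q$ and small $\theta>0$, $\mathbb E\|\Pi_l\mathbf q\|^{-\theta}\le Ce^{-cl}$ uniformly in $E$. In particular $\inf\gamma>0$. At fixed $E$ and $\epsilon>0$, the probability that $|\ln\|\Pi_l\mathbf q\|-l\gamma|>\epsilon l$ is exponentially small in $l$ [16].

**(R4)** The $M_a$ generate a strongly irreducible, proximal semigroup [16], so the renewal theorem of Ref. [17] applies. Let $\varphi(\mathbf e,z)$ be continuous and compactly supported, with $\mathbf e$ a direction in the plane and $z\in\mathbb R$. Let $\mathbf e_l$ be the direction of $\Pi_l\mathbf q$, and $\mu_{\rm st}$ the stationary law of directions. As $\sigma\to\infty$,

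$$\sum_l\mathbb E\,\varphi\big(\mathbf e_l,\ln\|\Pi_l\mathbf q\|-\sigma\big)\to\frac1\gamma\int d\mu_{\rm st}(\mathbf e)\int dz\,\varphi(\mathbf e,z).$$

### 1. Reduction to a finite chain

Reflection symmetry gives $d_{-r}=-d_r$, so $\Delta x=\sum_{r\ge1}is_r(d_r-d_{-r})$. On the chain $[1,N]$, define

$$\Delta_N(t)=\sum_{r\ge1}is_r\sum_{a=1}^{N-r}\mathbb E\big[\langle a|X(t)-X|a+r\rangle-\langle a+r|X(t)-X|a\rangle\big].$$

Write $X(t)-X=\int_0^tv(s)\,ds$. By Duhamel's formula and (L), cutting a bond at distance at least $N/4$ from both sites changes an averaged matrix element by at most $C(1+t)^2e^{-cN}$. Terms with $r>N/4$ are negligible because of the decay of $s_r$.

In $\Delta_{2N}$, the terms with $a\le N/2$ or $a>3N/2$ therefore reproduce $\Delta_N$. The other $N$ values of $a$ reproduce the infinite chain. Thus

$$\Delta_{2N}(t)-\Delta_N(t)=N\Delta x(t)+O\big((1+t)^2e^{-cN}\big).$$

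Let $\mathcal I_N=\int_0^\infty te^{-t/T}\Delta_N\,dt$. For $N\ge\lambda^{3/2}$ the error above integrates to $o(1)$. It suffices to prove

$$\mathcal I_N/N=\tfrac12A\lambda^2+o(\lambda^2)\qquad\text{for }\lambda^{3/2}\le N\le3\lambda^{3/2}.\tag{B1}$$

### 2. The weight of a pair of levels

Let $\phi_i$ be the real eigenvectors of the finite chain. For a pair of levels put $\omega=E_i-E_j$ and $\bar E=(E_i+E_j)/2$. Expanding in this basis gives

$$\mathcal I_N=\mathbb E\sum_{i\ne j}X_{ij}Y_{ij}f(\omega),\qquad f(\omega)=\frac{2\eta\omega^2}{(\eta^2+\omega^2)^2},\tag{B2}$$

where

$$Y_{ij}=-\frac1\omega\sum_{r\geq1}s_r\sum_{a=1}^{N-r}\big[\phi_i(a)\phi_j(a+r)-\phi_i(a+r)\phi_j(a)\big].$$

For $r=1$ the bracket is the Wronskian $W(a)=\omega\sum_{b\le a}\phi_i(b)\phi_j(b)$. For general $r$, propagate both vectors from the sites $a,a+1$, and replace $E_i,E_j$ by $\bar E$ in the transfer matrices. The bracket becomes $B_r(a)W(a)$, where

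$$B_r(a)=\det(H_{[a+1,a+r-1]}-\bar E),\qquad B_1=1.$$

After summation over $a$, the error is at most $C^r|\omega|O_{ij}$, with

$$O_{ij}=\sum_{|a-b|\le1}|\phi_i(a)\phi_j(b)|\le3.$$

Extending the sum to $a\le N$, using the site energies of the infinite chain, costs an error of the same form.

The determinant $B_r$ is affine in each site energy, so $\mathbb EB_r=U_{r-1}(-E/2)$ at fixed energy $E$. The mean of $\sum_rs_rB_r$ is therefore $w(E)$. Define

$$\Upsilon(E)=\max_{b\le N}\Big|\sum_{a<b}\Big(\sum_rs_rB_r(a;E)-w(E)\Big)\Big|.$$

Exchanging the sums over $a$ and $b$ and using orthogonality, we obtain

$$|Y_{ij}-w(\bar E)X_{ij}|\le C\,[1+\Upsilon(\bar E)]\,O_{ij}.\tag{B3}$$

In particular, $|X_{ij}Y_{ij}|\le CN^2$ always.

### 3. Anchoring the pair at two sites

The weights

$$Q_{ij}(x,y)=[\phi_i(x)\phi_j(y)-\phi_i(y)\phi_j(x)]^2$$

satisfy $\sum_{x<y}Q_{ij}(x,y)=1$. We insert this identity in Eq. (B2) and put $R=y-x$. Let $\mathbb E_{xy}$ denote the average over $\varepsilon_x,\varepsilon_y$ only.

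By the Cauchy–Binet formula, the determinant in (R2) is a sum over pairs of levels with weights $Q_{ij}$. Take $\mathrm{Im}\,z=\nu$ and cover an interval $I$ by windows of width $\nu\le|I|$. This gives

$$\mathbb E_{xy}\sum_{i\ne j}Q_{ij}(x,y)\,\mathbf 1[\bar E\in I,\ |\omega|\le\nu]\le C|I|\nu,\tag{B4}$$

for all values of the other site energies.

Put $\delta=\eta\lambda^{10}$, and call a pair a *doublet* if $\eta\lambda^{-10}\le|\omega|\le\delta$. Summing Eq. (B4) over dyadic frequency ranges shows that all other pairs contribute $O(N^4\lambda^{-10})=o(1)$ to $\mathcal I_N$.

Divide the energy axis into cells $I$ of length $\delta$. The same dyadic sum gives

$$\mathbb E_{xy}\sum_{\text{doublets},\ \bar E\in I}Q_{ij}(x,y)f(\omega)\le C\delta.\tag{B5}$$

Fix $x$, $y$ and a cell with center $E$. We call the remaining site energies *good* if two conditions hold:

- Every interval $\Lambda\subset[1,N]\setminus\{x,y\}$ satisfies $|\langle a|(H_\Lambda-E)^{-1}|b\rangle|\le e^{\lambda^{0.1}-c|a-b|}$ for all $a,b\in\Lambda$.
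- $\Upsilon(E)\le\lambda^{0.8}$ for all values of $\varepsilon_x,\varepsilon_y$.

The first condition fails with probability $O(\zeta)$, by (R1), Markov's inequality and a union bound.

For the second, changing one site energy changes each partial sum in $\Upsilon$ by at most $C$. The squares of these changes sum to at most $CN$. The bounded-differences inequality [18] bounds the failure probability by $CNe^{-c\lambda^{1.6}/N}=O(\zeta)$.

Goodness does not depend on $\varepsilon_x,\varepsilon_y$. By Eq. (B5), the bad configurations contribute only $O(N^4\zeta)$ in total.

### 4. The two-level problem

Assume that the configuration is good. For $|E'-E|\le3\delta$, let $u_x(E')$ solve $(H-E')u=0$ away from $x,y$, with $u(x)=1$ and $u(y)=0$. Define $u_y(E')$ symmetrically. An eigenvector of energy $E'$ is exactly

$$\phi=\phi(x)\,u_x(E')+\phi(y)\,u_y(E').$$

Goodness gives $|u_x(a;E)|\le Ce^{\lambda^{0.1}-c|a-x|}$ and $\|u_x(E')-u_x(E)\|\le CT^{-1/2}$. The same holds for $u_y$.

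Let $m=\lceil\lambda^{0.3}\rceil$. If $R\le3m$, both states of a doublet lie within $O(m)$ sites of $x$, up to $O(\zeta)$. Then $|X_{ij}|\le Cm$, and $|Y_{ij}|\le C\lambda^{0.8}$ by Eq. (B3). By Eq. (B5), these terms contribute $O(N\lambda^{1.4})$, which is negligible in Eq. (B1).

Now let $R>3m$. The Schur complement of $H-E'$ on $\{x,y\}$ has the form

$$\begin{pmatrix}\varepsilon_x-\alpha&g\\g&\varepsilon_y-\beta\end{pmatrix},\qquad \alpha=E'+u_x(x-1)+u_x(x+1),\qquad |g|^{-1}=|\det(H_{[x+1,y-1]}-E')|,$$

with $\beta$ defined like $\alpha$. These coefficients do not depend on $\varepsilon_x,\varepsilon_y$. The derivative of this matrix in $E'$ is minus the Gram matrix of $u_x,u_y$, so both of its eigenvalues decrease strictly with $E'$.

From now on, evaluate $\alpha,\beta,g$ and the norms $\mathcal N_x=\|u_x\|$, $\mathcal N_y=\|u_y\|$ at $E$. Rescale rows and columns by these norms. The Gram matrix becomes $1+O(\zeta)$ throughout the window. The Schur complement becomes $h-(E'-E)+O(\zeta\eta)$, where

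$$h=\begin{pmatrix}a_x&\tau\\\tau&a_y\end{pmatrix},\qquad a_x=\frac{\varepsilon_x-\alpha}{\mathcal N_x^2},\quad a_y=\frac{\varepsilon_y-\beta}{\mathcal N_y^2},\quad\tau=\frac g{\mathcal N_x\mathcal N_y}.$$

Put $\bar a=(a_x+a_y)/2$, $\xi=a_x-a_y$ and $\Omega=\sqrt{\xi^2+4\tau^2}$. The cell contains a doublet exactly when $|\bar a|\le\delta/2$ and $\eta\lambda^{-10}\le\Omega\le\delta$, up to shifts $O(\zeta\eta)$ of these limits. The doublet is then unique, and $|\omega|=\Omega+O(\zeta\eta)$.

Since $\Omega\gtrsim\eta\lambda^{-10}$, the vectors $(\mathcal N_x\phi(x),\mathcal N_y\phi(y))$ agree with the normalized eigenvectors of $h$ up to $O(\zeta)$. The two states are therefore, up to $O(\zeta)$, a rotation of $u_x/\mathcal N_x$ and $u_y/\mathcal N_y$. The rotation angle $\vartheta$ satisfies $|\sin\vartheta\cos\vartheta|=|\tau|/\Omega$. It follows that

$$Q_{ij}=\frac{1+O(\zeta)}{\mathcal N_x^2\mathcal N_y^2},\qquad |X_{ij}|=\frac{|\tau|}\Omega\big[R+O(\lambda^{0.1})\big]+O(\zeta),\qquad O_{ij}\le C\frac{|\tau|}{\Omega}+O(\zeta).$$

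Within the cell, $w$ and $\Upsilon$ vary by $O(N\delta)$. Equation (B3) then yields

$$X_{ij}Y_{ij}=\frac{\tau^2}{\Omega^2}\big[w(E)R^2+O(R\lambda^{0.8})\big]+O(\zeta).$$

We can now average over the two site energies. The Jacobian in $d\varepsilon_x\,d\varepsilon_y=\mathcal N_x^2\mathcal N_y^2\,d\bar a\,d\xi$ cancels the norms in $Q_{ij}$. Counting both orderings of $i,j$, the integral over $\xi$ is

$$2\int d\xi\,\frac{\tau^2}{\Omega^2}f(\Omega)=\Phi(T|\tau|),\qquad\Phi(s)=\frac{2\pi s^2}{(1+4s^2)^{3/2}}.$$

Removing the cutoffs on $\Omega$ has cost $O(\lambda^{-10})$ here.

On the region of integration, $\varepsilon_x=\alpha+O(\zeta)$ and $\varepsilon_y=\beta+O(\zeta)$. Let $\varrho$ be the sum of the oscillations of $\rho$ over these two neighborhoods. The contribution of $(x,y,I)$ to $\mathcal I_N$ is

$$\delta\,\Big\{\Phi(T|\tau|)\big[w(E)R^2\rho(\alpha)\rho(\beta)+O(R^2\varrho+R\lambda^{0.8})\big]+O(\lambda^{-7})\Big\}.\tag{B6}$$

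The last term sums to $o(1)$ over all sites and cells.

### 5. Summation over distances

**Lemma B.** *For unit vectors $\mathbf p,\mathbf q$, let $F_l(\sigma)=\mathbb E\,\Phi(e^\sigma/|\mathbf p\cdot\Pi_l\mathbf q|)$. Then $\sum_{l\ge2}F_l(\sigma)\le C$, uniformly in $\mathbf p,\mathbf q,\sigma,E$. At fixed $\mathbf p,\mathbf q,E$, the sum tends to $\pi/(2\gamma)$ as $\sigma\to\infty$. For each $\epsilon>0$, the terms with $|\gamma l/\sigma-1|>\epsilon$ contribute $o(1)$.*

*Proof.* For a unit vector $\mathbf e$, put $\Xi=|\mathbf p\cdot M_2M_1\mathbf e|\le C$. The scalar product is affine in each of $\varepsilon_1-E$ and $\varepsilon_2-E$. Its coefficients are $p_1e_1$, $p_2e_1$, $-p_1e_2$ and $-p_1e_1-p_2e_2$, and the largest of them in modulus is at least $c$.

The bounded density gives $\mathbb E|a(\varepsilon-E)+b|^{-1/4}\le C\max(|a|,|b|)^{-1/4}$. Applying this twice yields $\mathbb E\,\Xi^{-1/4}\le C$.

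Since $\Phi(s)\le C\min(s^{1/4},s^{-1/4})$, the continuous function $\varphi(\mathbf e,z)=\mathbb E\,\Phi(e^{-z}/\Xi)$ satisfies

$$\varphi\le Ce^{-|z|/4},\qquad\int\varphi\,dz=\int_0^\infty\Phi(s)\frac{ds}s=\frac\pi2.$$

Moreover,

$$F_l(\sigma)=\mathbb E\,\varphi\big(\mathbf e_{l-2},\ln\|\Pi_{l-2}\mathbf q\|-\sigma\big).$$

Consider the visits of $\ln\|\Pi_l\mathbf q\|$ to any unit interval. By the Markov property at the first visit and (R3), their mean number is at most $\sum_lCe^{-cl}\le C$. This proves the uniform bound. It also extends (R4) to $\varphi$ by truncation in $z$, which gives the limit.

Finally, suppose $|\gamma l/\sigma-1|>\epsilon$. For $l<c\sigma$, the bound $\ln\|\Pi_l\|\le Cl$ gives $F_l\le Ce^{-\sigma/8}$. For $l\ge c\sigma$, the large-deviation estimate in (R3) makes $F_l$ exponentially small in $l$. ∎

We return to Eq. (B6). Goodness gives $|\tau|\le e^{\lambda^{0.1}-c(R-2)}$, so distances $R>C_1\lambda$ are negligible for large $C_1$. We take $C_1>2/\inf\gamma$. Pairs with a site within $m$ of an end of the chain contribute $O(m\lambda^3)=o(N\lambda^2)$.

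For the other pairs, compute $\alpha,\mathcal N_x$ on the block $[x-m,x+m]$, and $\beta,\mathcal N_y$ on $[y-m,y+m]$. On good configurations this changes them by $O(\zeta)$. At a further cost $O(\zeta)$, replace goodness by the condition $\mathcal N_x,\mathcal N_y\le Ce^{\lambda^{0.1}}$, which involves only the two blocks.

The determinant $1/|g|$ is the modulus of an entry of $M_{y-1}\cdots M_{x+1}$. Separating the first and last $m$ factors gives

$$T|\tau|=\frac{e^\sigma}{|\mathbf p\cdot\Pi\,\mathbf q|},\qquad\sigma=\lambda+O(m).$$

Here $\Pi$ is the product of the $l=R-2m-1$ middle matrices. The quantities $\mathbf p,\mathbf q,\sigma,\alpha,\beta$ depend only on the two blocks. They are independent of $\Pi$, and their joint law does not depend on $x$ or $R$.

Each distance $R$ occurs $N[1+O(\lambda^{-1/2})]$ times. Averaging over the offset of the grid of cells turns $\sum_I\delta$ into $\int dE$. With the uniform bound of Lemma B, we obtain

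$$\frac{\mathcal I_N}{N\lambda^2}=\int dE\;\mathbb E\Big[w(E)\rho(\alpha)\rho(\beta)\sum_{3m<R\le C_1\lambda}\frac{R^2}{\lambda^2}F_l(\sigma)+O(\varrho)\Big]+o(1).\tag{B7}$$

The sum over $R$ is uniformly bounded. For fixed $E,\mathbf p,\mathbf q$, it tends to $\pi/(2\gamma^3)$ by Lemma B.

This convergence also holds in probability for the random vectors $\mathbf p,\mathbf q$. Their slopes are independent and obey the recursion $z\mapsto\varepsilon-E-1/z$, up to a sign. They therefore have densities bounded by $\|\rho\|_\infty$ and are tight, uniformly in $m$. Egorov's theorem then applies.

The variables $\alpha$ and $\beta$ are independent. By (R1), each converges in law to

$$\alpha_\infty=E+\langle-1|(H_{(-\infty,-1]}-E)^{-1}|-1\rangle+\langle1|(H_{[1,\infty)}-E)^{-1}|1\rangle.$$

This variable has a density, so it is almost surely a continuity point of $\rho$. Hence $\mathbb E\varrho\to0$ and $\mathbb E\rho(\alpha)\rho(\beta)\to[\mathbb E\rho(\alpha_\infty)]^2$.

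Lastly, $\langle0|(H-z)^{-1}|0\rangle=1/[\varepsilon_0-\alpha_\infty(z)]$, and $\alpha_\infty(E+i0)$ is real. Averaging the imaginary part over $\varepsilon_0$ gives $\mathbb E\rho(\alpha_\infty)=n(E)$ for almost every $E$.

By dominated convergence, the right-hand side of Eq. (B7) tends to

$$\frac\pi2\int\frac{w(E)\,n(E)^2}{\gamma(E)^3}\,dE=\frac A2.$$

This proves Eq. (B1) and Theorem 2. ∎

## References

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] T. Prat, D. Delande, and N. Cherroret, Phys. Rev. A **99**, 023629 (2019).

[3] L. Tessieri, Z. Akdeniz, N. Cherroret, D. Delande, and P. Vignolo, Phys. Rev. A **103**, 063316 (2021).

[4] R. Sajjad et al., Phys. Rev. X **12**, 011035 (2022).

[5] J. Janarek, B. Grémaud, J. Zakrzewski, and D. Delande, Phys. Rev. B **105**, L180202 (2022).

[6] F. Noronha and T. Macrì, arXiv:2203.16719; F. Noronha, J. A. S. Lourenço, and T. Macrì, arXiv:2206.02922.

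[7] J. Janarek et al., arXiv:2307.15354; P. Dornelas and G. J. Ferreira, arXiv:2606.10067; Q. Peng, K. Sacha, and C. Fan, arXiv:2607.07225.

[8] N. F. Mott, Philos. Mag. **22**, 7 (1970); V. L. Berezinskii, Sov. Phys. JETP **38**, 620 (1974).

[9] W. Kirsch, O. Lenoble, and L. Pastur, arXiv:math-ph/0307034.

[10] A. Klein, O. Lenoble, and P. Müller, Ann. Math. **166**, 549 (2007).

[11] H. Kunz and B. Souillard, Commun. Math. Phys. **78**, 201 (1980); M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); M. Aizenman and S. Warzel, *Random Operators* (AMS, 2015).

[12] N. H. Bingham, C. M. Goldie, and J. L. Teugels, *Regular Variation* (Cambridge, 1987), Sec. 1.7.

[13] J. V. Bellissard and P. D. Hislop, arXiv:math-ph/0605042; J.-M. Combes, F. Germinet, and P. D. Hislop, arXiv:1008.5344.

[14] B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).

[15] N. Minami, Commun. Math. Phys. **177**, 709 (1996).

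[16] R. Carmona, A. Klein, and F. Martinelli, Commun. Math. Phys. **108**, 41 (1987); P. Bougerol and J. Lacroix, *Products of Random Matrices with Applications to Schrödinger Operators* (Birkhäuser, 1985).

[17] Y. Guivarc'h and É. Le Page, Ann. Inst. H. Poincaré Probab. Stat. **52**, 503 (2016), arXiv:1204.6004, Theorem B.

[18] C. McDiarmid, in *Surveys in Combinatorics* (Cambridge, 1989), p. 148.
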